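\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\pp}[1]{\langle #1^{m-1}\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\title[An Atiyah-Jones theorem for cscK metrics]{An Atiyah-Jones theorem for constant scalar curvature K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the set of all configurations of $n$ points on an arbitrary polarized manifold whose blowup admits a cscK metric in a given class. We show that for suitable classes it has the homotopy groups of the full configuration space, in a range of degrees which grows with $n$. The proof rests on a numerical existence criterion which allows the points to be arbitrarily close to each other. As an application we compute the stable rational cohomology ring of the moduli space of cscK blowups of projective space, including the scalar-flat blowups of $\mathbf{P}^2$.
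\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a complex projective manifold of dimension $m\geq 2$ with an ample line bundle $L$, and write $V=L^m$. Given distinct points $p_1,\ldots,p_n\in M$, let $X=\Bl_{p_1,\ldots,p_n}M$ and let $E=E_1+\ldots+E_n$ be the exceptional divisor. We are interested in constant scalar curvature K\"ahler (cscK) metrics on $X$ in the class
\[ \alpha = L-\epsilon E. \]
Here and below $\epsilon>0$ is rational, and we omit pullbacks from the notation.

Suppose that $M$ itself has a cscK or extremal metric, the points are fixed, and $\epsilon\to0$. The existence problem is then related to the stability of the points under the automorphism group, by work of Arezzo-Pacard~\cite{AP06,AP09}, Arezzo-Pacard-Singer~\cite{APS}, Stoppa~\cite{Sto} and Sz\'ekelyhidi~\cite{Sz1}. Sharp results for one point are due to Sz\'ekelyhidi~\cite{Sz2} and Dervan-Sektnan~\cite{DS}, and Boucksom-Jonsson-Trusiani~\cite{BJT} have given a variational approach. With several points the admissible size of $\epsilon$ in these results depends on the configuration, and control is lost as points approach each other (see \cite[Section 3.2.2]{Sz2}). They therefore say little about the set of \emph{all} solutions with given $n$ and $\epsilon$.

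In gauge theory the corresponding global question is the subject of the Atiyah-Jones conjecture~\cite{AJ}. It asserts that as the charge grows, the moduli space of instantons acquires the homotopy type of the space of all connections modulo gauge. Taubes~\cite{Tau89} proved a stable version, and Boyer-Hurtubise-Mann-Milgram~\cite{BHMM} proved the conjecture on $S^4$. Taubes's existence theorem for anti-self-dual metrics~\cite{Tau92} suggests that for metrics the number of blowups should play the role of the charge. See Kim-LeBrun-Pontecorvo~\cite{KLP} and Sj\"ostr\"om Dyrefelt~\cite{SD} for K\"ahler existence results in this spirit. Our goal is an Atiyah-Jones theorem for the cscK equation.

Write $\Conf_n(M)$ for the space of unordered configurations of $n$ distinct points. Let
\[ \U_{n,\epsilon}\subset\Conf_n(M) \]
consist of the configurations for which $X$ has no non-zero holomorphic vector fields and $\alpha$ contains a cscK metric. This is an open set by the implicit function theorem~\cite{LS}. We set
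\[ \Lambda = 1+\big|\log (n\epsilon^m/V)\big|. \]
Note that $n\epsilon^m/V$ is the fraction of the volume removed by blowing up. The main result is the following, in which no stability assumption is made on $(M,L)$.

\begin{thm}\label{thm:main}
There are constants $w_0,C>0$, depending only on $(M,L)$, such that the following holds whenever
\begin{equation}\label{eq:range}
 n\epsilon^{m-1}\geq w_0\quad\text{and}\quad n\epsilon^m\leq C^{-1}.
\end{equation}
Let $k=\lfloor (C\Lambda^2\epsilon)^{-1}\rfloor$. Then the complement of $\U_{n,\epsilon}$ is contained in a closed algebraic subset of codimension greater than $k$, and the inclusion
\[ \U_{n,\epsilon}\to\Conf_n(M) \]
induces isomorphisms on homotopy groups up to degree $2k$. If $M$ is Fano, we can take $w_0=-K_M\cdot L^{m-1}/(m-1)$, which is the value of $n\epsilon^{m-1}$ giving scalar-flat metrics.
\end{thm}

Throughout the range \eqref{eq:range} we have $k\geq\lfloor n^{1/m}/C\rfloor$, and for surfaces with $n\epsilon$ fixed, $k$ is of order $n/(\log n)^2$. The bound on the codimension is optimal up to the factor $C\Lambda^2$. Indeed, if more than $d/\epsilon$ of the points lie on a fixed curve of degree $d$, then $\alpha$ is not even a K\"ahler class, and this is a condition of codimension $O(\epsilon^{-1})$.

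Theorem~\ref{thm:main} allows us to calculate the stable topology of the space of solutions. Let $\Gamma_n(M)$ be the space of those sections of the fiberwise one-point compactification of $TM$ whose intersection number with the zero section is $n$. For $(M,L)=(\mathbf{P}^m,\mathcal{O}(1))$ let
\[ \mathcal{M}_{n,\epsilon}=[\U_{n,\epsilon}/PGL(m+1,\mathbf{C})] \]
be the moduli stack of the resulting cscK manifolds. Introduce variables $c_i,x_i$ of degree $2i$ and the polynomials
\[ \begin{aligned}
 \chi(h)&=h^{m+1}+c_2h^{m-1}+\ldots+c_{m+1},\\
 x(h)&=nh^m+x_1h^{m-1}+\ldots+x_m.
\end{aligned} \]
Let $\sum_{j=0}^m r_{2m-j}h^j$ be the remainder of $x(x-\chi')$ on division by $\chi$.

\begin{cor}\label{cor:stable}
The following hold in any fixed range of degrees, for all sufficiently large $n$ and all $\epsilon$ satisfying \eqref{eq:range}.
\begin{enumerate}
\item We have $H_*(\U_{n,\epsilon};\mathbf{Z})\cong H_*(\Gamma_n(M);\mathbf{Z})$, and the rational Betti numbers of $\U_{n,\epsilon}$ are independent of $n$ and $\epsilon$.
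\item For $M=\mathbf{P}^m$ there is an isomorphism of rings
\[ H^*(\mathcal{M}_{n,\epsilon};\mathbf{Q})\cong
 \mathbf{Q}[c_2,\ldots,c_{m+1},x_1,\ldots,x_m]/(r_m,\ldots,r_{2m}), \]
and the $r_i$ form a regular sequence.
\end{enumerate}
\end{cor}

Part (2) can be compared with the Madsen-Weiss theorem~\cite{MW} on the stable cohomology of the moduli space of constant curvature Riemann surfaces. For example, when $m=2$ and $\epsilon=3/n$ we get the moduli space of scalar-flat K\"ahler metrics on $n$-point blowups of $\mathbf{P}^2$ with exceptional curves of equal area. Its stable Poincar\'e series is $(1+t^4)/(1-t^2)$.

To bound the codimension in Theorem~\ref{thm:main} we must produce metrics for special configurations, over which we have no metric control. This is done with the next result.

\begin{thm}\label{thm:criterion}
There are constants $w_0,C_0>0$, depending only on $(M,L)$, such that if $n\epsilon^{m-1}\geq w_0$ and
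\[ L-C_0\Lambda^2\epsilon E\quad\text{is nef}, \]
then $X$ has no non-zero holomorphic vector fields, and $\alpha$ contains a cscK metric. If $M$ is Fano, we can take $w_0=-K_M\cdot L^{m-1}/(m-1)$.
\end{thm}

Nefness of $L-\epsilon E$ is obviously necessary. So once $n\epsilon^{m-1}\geq w_0$, the only obstruction, up to the factor $C_0\Lambda^2$, is that the class has to be K\"ahler. The proof uses no gluing. We verify uniform K-stability directly, and then appeal to the uniform Yau-Tian-Donaldson correspondence of Trusiani~\cite{Tru}.

In Section~\ref{sec:vol} we express the invariants of a test-configuration through volumes of divisors. Section~\ref{sec:estimate} contains the main new estimate, Proposition~\ref{prop:loss}. It is used in Section~\ref{sec:Kstab} to prove Theorem~\ref{thm:criterion}, and in Section~\ref{sec:top} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:stable}.

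\section{Volumes and K-stability}\label{sec:vol}

\subsection{Positive intersection products}
Let $Y$ be a projective manifold of dimension $m$. For $\mathbf{R}$-divisors we write $P\leq Q$ if $Q-P$ is effective. Each big divisor $P$ has a positive intersection product $\pp{P}$. This is a curve class which depends continuously on $P$, and it equals $P^{m-1}$ if $P$ is nef. We use the following facts from Boucksom-Favre-Jonsson~\cite{BFJ}.
\begin{itemize}
\item[(V1)] On the big cone $\vol^{1/m}$ is concave, and $\vol$ is $C^1$. Its derivative at $P$ in the direction $G$ is $m\,G\cdot\pp{P}$.
\item[(V2)] If $P\leq Q$ are big and $N$ is nef, then $0\leq N\cdot\pp{P}\leq N\cdot\pp{Q}$.
\item[(V3)] If $F$ is a prime divisor and $P$ is a big $\mathbf{Q}$-divisor, then $F\cdot\pp{P}$ is the restricted volume of $P$ along $F$.
\end{itemize}
By (V3), if $G$ is effective then $G\cdot\pp{P}\geq0$, and this number does not decrease when we add to $P$ a positive multiple of a base point free divisor.

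\begin{lem}\label{lem:concave}
Let $G$ be an effective divisor.
\begin{enumerate}
\item If $P$ is big, $P\leq Q\leq P+G$ and $\vol(Q)\leq V$, then
\[ \vol(Q)-\vol(P)\leq \frac{mV}{\vol(P)}\,G\cdot\pp{P}. \]
\item If $R-G$ is big, then $G\cdot\pp{R}\leq\vol(R)-\vol(R-G)$.
\end{enumerate}
\end{lem}
\begin{proof}
By (V1), for any big $P$ and $P'$,
\[ \vol(P)^{\frac{m-1}{m}}\Big(\vol(P')^{\frac1m}-\vol(P)^{\frac1m}\Big)\leq (P'-P)\cdot\pp{P}. \]
For (1) take $P'=P+G$, and use that $b^m-a^m\leq mb^{m-1}(b-a)$ for $0\leq a\leq b$. For (2) apply the inequality to the pair $R$, $R-G$.
\end{proof}

\subsection{Test-configurations}
In this subsection $X$ can be any projective manifold of dimension $m$, with an ample $\mathbf{Q}$-divisor $\alpha$. Write
\[ \kappa=\frac{K_X\cdot\alpha^{m-1}}{\alpha^m}, \]
and let $A_X$ denote the log discrepancy. We follow Boucksom-Hisamoto-Jonsson~\cite{BHJ}. After compactifying and pulling back, a normal ample test-configuration gives a smooth $\mathbf{C}^*$-equivariant modification $\mathcal{X}\to X\times\mathbf{P}^1$, with central fiber $\sum_Z b_ZZ$, and a $\mathbf{Q}$-divisor
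\[ \mathcal{L}=\alpha+\sum_Z b_Zt_ZZ. \]
Adding a multiple of the central fiber, we can assume that $\mathcal{L}$ is big and semiample and that all $t_Z>0$. The restriction $v_Z$ of $b_Z^{-1}\ord_Z$ to $\mathbf{C}(X)$ is a divisorial valuation, except for the strict transform $Z_0$ of $X\times\{0\}$, which gives the trivial valuation. Let $\tau=t_{Z_0}$. The relative log canonical divisor is
\[ \mathcal{K}=K_X+\sum_Z b_ZA_X(v_Z)Z, \]
and the non-Archimedean Mabuchi and $J$-functionals are
\[ \mathbf{M}=\frac{1}{\alpha^m}\Big(\mathcal{K}\cdot\mathcal{L}^m-\frac{m\kappa}{m+1}\mathcal{L}^{m+1}\Big),\qquad
 \mathbf{J}=\tau-\frac{\mathcal{L}^{m+1}}{(m+1)\alpha^m}. \]
One calls $(X,\alpha)$ uniformly K-stable if there is a $c>0$ with $\mathbf{M}\geq c\,\mathbf{J}$ for all test-configurations. The next result is a special case of \cite[Theorem A]{Tru}, which builds on Chen-Cheng~\cite{CC}, Li~\cite{Li1,Li2} and Boucksom-Jonsson~\cite{BJ}. See also Darvas-Zhang~\cite{DZ}.

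\begin{thm}[Trusiani]\label{thm:YTD}
If $X$ has no non-zero holomorphic vector fields and $(X,\alpha)$ is uniformly K-stable, then $\alpha$ contains a cscK metric.
\end{thm}

By a \emph{slice} we will mean a big divisor $P=\alpha-D$ on a smooth projective modification $Y\to X$, where $D=\sum d_jF_j$ is a given effective divisor and the $F_j$ are distinct prime divisors. For a slice we define
\[ \begin{aligned}
 \eta(P)&=\alpha^m-\vol(P),\\
 H(P)&=\sum_{d_j>0}A_X(F_j)\,F_j\cdot\pp{P},\\
 \Phi(P)&=K_X\cdot\pp{P}+H(P)-\kappa\vol(P).
\end{aligned} \]
Both $\eta(P)$ and $H(P)$ are non-negative. Versions of the following formulas appear in Xia~\cite{Xia}, Dervan-Legendre~\cite{DL} and Li~\cite{Li2}. We include a proof of the form that we need.

\begin{prop}\label{prop:slices}
For each test-configuration there are slices $P_t=\alpha-D_t$, for $t\in[0,\tau)$, all on the same $Y$, such that
\[ \mathbf{M}=\frac{m}{\alpha^m}\int_0^\tau\Phi(P_t)\,dt,\qquad
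 \mathbf{J}=\frac{1}{\alpha^m}\int_0^\tau\eta(P_t)\,dt. \]
The coefficients of $D_t$ are convex, rational piecewise linear functions vanishing at $t=0$. In particular $\vol(P_t)^{1/m}$ is concave and non-increasing.
\end{prop}
\begin{proof}
Choose $Y$ so that for each $Z\neq Z_0$ we have $v_Z=\lambda_Z\ord_{F}$, with $F$ a prime divisor on $Y$. Let $F_j$ be the divisors that occur, and set
\[ d_j(t)=\max\{(t-t_Z)/\lambda_Z\,:\,v_Z=\lambda_Z\ord_{F_j}\}. \]
For small $x$ define
\[ P_{t,x}=\alpha+xK_X-\sum_j\big(d_j(t)-xA_X(F_j)\big)_+F_j, \]
where the subscript denotes the positive part. Let $P_t=P_{t,0}$.

Let $\zeta$ be the coordinate on $\mathbf{P}^1$. For rational $x$ and divisible $l$, the sections of $l(\mathcal{L}+x\mathcal{K})$ are spanned by the products $\zeta^{-i}f$, where $i\geq0$, $f$ is a section of $l(\alpha+xK_X)$, and
\[ v_Z(f)\geq i-l\big(t_Z+xA_X(v_Z)\big)\quad\text{for all }Z. \]
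For $Z=Z_0$ this says $i\leq l\tau$, and the remaining conditions say that $f$ is a section of $lP_{i/l,x}$. Summing over $i$ and letting $l\to\infty$, we get
\begin{equation}\label{eq:volslice}
 \vol(\mathcal{L}+x\mathcal{K})=(m+1)\int_0^\tau\vol(P_{t,x})\,dt.
\end{equation}
Some multiple of $\mathcal{L}$ has a section which does not vanish along $Z_0$, so $P_\tau$ is $\mathbf{Q}$-effective. By convexity $P_t\geq(1-t/\tau)\alpha+(t/\tau)P_\tau$, so $P_t$ is big for $t<\tau$. The volume is locally Lipschitz, so we can differentiate \eqref{eq:volslice} at $x=0$ under the integral sign. Using (V1) on both $\mathcal{X}$ and $Y$ gives
\[ \mathcal{K}\cdot\mathcal{L}^m=m\int_0^\tau\big(K_X\cdot\pp{P_t}+H(P_t)\big)\,dt. \]
Together with \eqref{eq:volslice} at $x=0$, this proves both formulas.
\end{proof}

\section{The main estimate}\label{sec:estimate}

We return to the blowup $X$ with $\alpha=L-\epsilon E$, and we write
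\[ w=E\cdot\alpha^{m-1}=n\epsilon^{m-1}. \]
Scaling $L$ and $\epsilon$ by the same integer leaves $\Lambda$ unchanged, so from now on we assume that $L$ is very ample. Fix an integer $a\geq1$ such that $TM\otimes L^{a-1}$ and $T^*M\otimes L^a$ are globally generated and $aL\pm K_M$ are nef.

For a set of indices $I$ let $E_I=\sum_{i\in I}E_i$. If $L-sE$ is nef, then $ns^m\leq V$, and intersecting with curves shows that $L-\sum s_iE_i$ is nef whenever $0\leq s_i\leq s$. Since $L-\rho E$ is ample for small $\rho>0$, it follows that $L-\sum s_iE_i$ is ample when $0<s_i<s$.

\subsection{Preliminary discussion}
Since $K_X=K_M+(m-1)E$, for any slice we have
\begin{equation}\label{eq:Phi}
 \Phi(P)=H(P)+\kappa\,\eta(P)-K_M\cdot\big(\alpha^{m-1}-\pp{P}\big)-(m-1)\ell(P),
\end{equation}
where
\[ \ell(P)=\sum_{i=1}^n\big(\epsilon^{m-1}-E_i\cdot\pp{P}\big) \]
is the volume lost by the exceptional divisors in passing from $\alpha$ to $P$. For large $w$ the constant $\kappa$ is comparable to $w$, and the second term in \eqref{eq:Phi} dominates the third. This is why blowing up improves stability. The difficulty lies in the last term. If $L-sE$ is nef, then (V2) bounds $\ell(P)$ by a multiple of $\eta(P)/s$, but $1/s$ is much larger than $w$. We will prove the following instead.

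\begin{prop}\label{prop:loss}
For each $\delta\in(0,1)$ there is a constant $C_0=C_0(M,L,\delta)$ such that if $L-C_0\Lambda^2\epsilon E$ is nef, then
\[ \ell(P)\leq\delta\,\big(H(P)+(1+w)\eta(P)\big) \]
for every slice with $\vol(P)\geq\delta V$.
\end{prop}

One should think of $H(P)$ as a perimeter. Differentiating the sections of $P$ to order $\sigma$ enlarges the volume by at most a multiple of $\sigma H(P)$, while it removes all base points of multiplicity less than $\sigma$. Differentiating sections to control base loci is a familiar device in the study of Seshadri constants, see Ein-K\"uchle-Lazarsfeld~\cite{EKL}. Here it lets us count the points $p_i$ at which $P$ has large multiplicity. The remaining points are too numerous to count, and for them we need to control the change in $L\cdot\pp{P}$ rather than in the volume. We do this by averaging over the divisors $P-yL$.

\subsection{Possible generalizations}
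The argument leaves several questions open. The factor $\Lambda^2$ comes from two uses of the pigeonhole principle, and we do not know whether it is needed. Removing it would give a range linear in $n$ for surfaces with $n\epsilon$ fixed. We also use sections of line bundles throughout, so we do not treat non-projective manifolds or irrational classes. Finally, the lower bound on $w$ excludes the regime of \cite{Sz2}, where $n$ is fixed and $\epsilon\to0$. Some such bound is unavoidable, since $(M,L)$ may be unstable.

\subsection{Differentiating sections}
By continuity it is enough to prove Proposition~\ref{prop:loss} when the coefficients of $D$ are rational. We take $\delta$ and all the parameters below to be rational too. Fix a slice with $\vol(P)\geq\delta V$, and abbreviate $H=H(P)$, $\eta=\eta(P)$. Enlarge the list of divisors $F_j$, allowing $d_j=0$, so that it includes all components of the pullback of $E$. Then
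\[ P=L-\sum_j q_jF_j,\qquad q_j=d_j+\epsilon\ord_{F_j}(E). \]
Let $B=\sum b_jF_j$, where $b_j=A_M(F_j)$ if $d_j>0$, and $b_j=0$ otherwise. As $E$ is smooth we have $\ord_F(E)\leq A_X(F)$, so
\[ A_M(F)=A_X(F)+(m-1)\ord_F(E)\leq mA_X(F). \]
It follows that
\begin{equation}\label{eq:BH}
 B\cdot\pp{P}\leq mH.
\end{equation}

Let $\gamma=\delta/(2m)$. In this section, for any divisor $Q$ we write $Q_y=Q-yL$. While $P_y$ is big, (V1) and (V2) show that the derivative of $\vol(P_y)$ is at least $-mV$. Hence $P_y$ is big for all $y\in[0,\gamma]$. If $Q\geq P$, then on this interval
\begin{equation}\label{eq:deriv}
 -\frac{d}{dy}\big(\vol(Q_y)-\vol(P_y)\big)=m\,L\cdot\big(\pp{Q_y}-\pp{P_y}\big)\geq0.
\end{equation}
Given $\sigma>0$, we will use the divisor
\begin{equation}\label{eq:Q}
 Q=L-\sum_j(q_j-\sigma b_j)_+F_j.
\end{equation}
It satisfies $P\leq Q\leq P+\sigma B$ and $Q\leq L$. From Lemma~\ref{lem:concave}, \eqref{eq:BH} and \eqref{eq:deriv} we obtain
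\begin{equation}\label{eq:volQ}
 0\leq\vol(Q_y)-\vol(P_y)\leq m^2\delta^{-1}\sigma H,\quad\text{for }y\in[0,\gamma].
\end{equation}

We view sections of $lP_y$ as sections of $l(1-y)L$ on $M$, and define
\[ \nu_i(y)=\inf\big\{l^{-1}\mult_{p_i}(f)\,:\,0\neq f\in H^0(Y,lP_y)\big\}, \]
where $l$ runs over sufficiently divisible positive integers. Multiplying by sections of $L$ which do not vanish at $p_i$ shows that $\nu_i$ is non-decreasing.

\begin{lem}\label{lem:diff}
Suppose that $L-sE$ is nef. Let $y\geq0$, $u\geq\epsilon$ and $\beta,\sigma>0$ satisfy
\[ y+\beta\leq\gamma,\qquad a\sigma+u/s<\beta. \]
Let $I$ be a set of indices such that $\nu_i(y+\beta)<\sigma$ for all $i\in I$, and define
\[ R=(1-y)L-\sum_j\max\big\{q_j-\sigma b_j,\ u\ord_{F_j}(E_I)\big\}F_j. \]
Then $R$ is big and $R\leq Q_y$. If $\ord_{F_j}(E_I)>0$, then the maximum above equals $u\ord_{F_j}(E_I)$. In addition
\[ E_i\cdot\pp{R}\geq u^{m-1}\quad\text{for all }i\in I. \]
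\end{lem}
\begin{proof}
The inequality $R\leq Q_y$ is clear, with equality if $I$ is empty. Suppose then that $I$ is non-empty. Given sections $f$ of $L^d$, $z$ of $L$, and $\xi$ of $TM\otimes L^{a-1}$, the expression
\[ \partial f=z^{d+1}\xi(f/z^d) \]
is a holomorphic section of $L^{d+a}$, equal to $z\xi(f)-d\cdot f\xi(z)$ in a local trivialization. By Cramer's rule, the lift of a local holomorphic vector field from $M$ to $Y$ has a pole along $F_j$ of order at most $\ord_{F_j}(K_{Y/M})=A_M(F_j)-1$. Therefore
\[ \ord_{F_j}(\partial f)\geq\ord_{F_j}(f)-A_M(F_j). \]
If $f$ vanishes at $p_i$, then for suitable $z$ and $\xi$ the multiplicity of $\partial f$ at $p_i$ is one less than that of $f$.

Take $l$ sufficiently divisible. For each $i\in I$ there is a section of $lP_{y+\beta}$ with multiplicity less than $l\sigma$ at $p_i$. Apply at most $l\sigma$ operators $\partial$ to make it non-zero at $p_i$, and multiply by a power of a section of $L$ which is non-zero there. Taking a general linear combination over $i\in I$, we obtain a section $f$ of $l(1-y-\beta+a\sigma)L$ with
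\[ f(p_i)\neq0\ \text{ for } i\in I,\qquad \ord_{F_j}(f)\geq l\big(q_j-\sigma A_M(F_j)\big)\ \text{ for all }j. \]
Suppose that $\ord_{F_j}(E_I)>0$. Then $\ord_{F_j}(f)=0$, so if $d_j>0$ we have $q_j-\sigma b_j\leq0$. If $d_j=0$, then $q_j=\epsilon\ord_{F_j}(E_I)$. This proves the claim about the maximum.

The class $(\beta-a\sigma)L-uE$ is ample on $X$. If $g$ is a section of its $l$-th multiple, then as a section of $l(1-y)L$ the product $fg$ satisfies
\[ l^{-1}\ord_{F_j}(fg)\geq\big(q_j-\sigma A_M(F_j)\big)_++u\ord_{F_j}(E). \]
Considering again the cases $d_j>0$ and $d_j=0$, we see that $fg$ is a section of $lR$. In particular $R$ is big. For $i\in I$ and large $l$, the sections $g$ restrict onto $H^0(E_i,\mathcal{O}(lu))$. Since $f(p_i)\neq0$, the restricted volume of $R$ along the strict transform of $E_i$ is at least $u^{m-1}$. The last claim now follows from (V3).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:loss}}
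Let $A>6/\gamma$ be a large integer, which will depend only on $M$, $L$ and $\delta$. Set $J=\lceil2\Lambda\rceil\leq3\Lambda$, and
\[ \beta=\frac{\gamma}{2J+2},\qquad \mu_0=AJ\epsilon,\qquad s=A^2J^2\epsilon,\qquad
 \sigma_*=\min\Big\{\frac{V}{w},\frac{\beta}{8a}\Big\}. \]
Note that $\beta\geq\gamma/(3J)$. If $C_0\geq9A^2$, then $L-sE$ is nef. Also $\mu_0/s<\beta/2$, so the condition $a\sigma+u/s<\beta$ of Lemma~\ref{lem:diff} holds whenever $\sigma\leq4\sigma_*$ and $u\leq\mu_0$.

We claim that if $C_0$ is large, depending on $A$, then
\begin{equation}\label{eq:scales}
 2\mu_0\leq\sigma_*\leq2^J\mu_0.
\end{equation}
The upper bound holds because $V/w=\epsilon V/(n\epsilon^m)\leq2^J\epsilon$. For the lower bound, $ns^m\leq V$ gives $V/w\geq s\geq2\mu_0$. Nefness also gives $C_0\Lambda^2\epsilon\leq V^{1/m}$, so $J^2\epsilon$ is as small as we like, and this yields $2\mu_0\leq\beta/(8a)$.

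Every index belongs to at least one of the sets
\[ \begin{aligned}
 I_1&=\{i\,:\,\nu_i(2\beta)<2\mu_0\},\\
 I_2&=\{i\,:\,\nu_i(2\beta)\geq2\mu_0,\ \nu_i(\gamma)<\sigma_*\},\\
 I_3&=\{i\,:\,\nu_i(\gamma)\geq\sigma_*\}.
\end{aligned} \]
Write $\ell_1=\sum_{i\in I_1}(\epsilon^{m-1}-E_i\cdot\pp{P})$. Since $E_i\cdot\pp{P}\geq0$, we have
\[ \ell(P)\leq\ell_1+(|I_2|+|I_3|)\epsilon^{m-1}. \]
We estimate the three terms in turn.

\subsubsection*{Small multiplicities}
For $y\in[0,\beta]$ apply Lemma~\ref{lem:diff} with $I=I_1$, $u=\epsilon$ and $\sigma=2\mu_0$. The resulting divisor satisfies $P_y\leq R\leq Q_y$. By (V3) we have $E_i\cdot\pp{P_y}\leq E_i\cdot\pp{P}$. Applying (V2) to the nef classes $L-sE_{I_1}$ and $L$, we get
\[ \begin{aligned}
 s\,\ell_1&\leq sE_{I_1}\cdot\big(\pp{R}-\pp{P_y}\big)\\
 &\leq L\cdot\big(\pp{R}-\pp{P_y}\big)\leq L\cdot\big(\pp{Q_y}-\pp{P_y}\big).
\end{aligned} \]
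By continuity the outer inequality holds for all real $y\in[0,\beta]$. Integrating it with the help of \eqref{eq:deriv} and \eqref{eq:volQ} gives $\beta s\,\ell_1\leq2m\delta^{-1}\mu_0H$. Thus
\begin{equation}\label{eq:I1}
 \ell_1\leq\frac{6m}{A\gamma\delta}\,H.
\end{equation}

\subsubsection*{Intermediate multiplicities}
Suppose that $I_2$ is non-empty, and divide $[2\beta,\gamma]$ into $2J$ intervals of length $\beta$. For $i\in I_2$, by \eqref{eq:scales} the function $\nu_i$ more than doubles on fewer than $J$ of them. So on one of these intervals, say $[y,y+\beta]$, we have $\nu_i(y+\beta)\leq2\nu_i(y)$ for at least half of the indices in $I_2$. Sort these indices dyadically by the size of $\nu_i(y)$. We find $\mu\in[2\mu_0,\sigma_*)$ and $I\subset I_2$ such that $|I|\geq|I_2|/(2J)$ and
\[ \nu_i(y)\geq\mu,\qquad\nu_i(y+\beta)<4\mu,\qquad\text{for }i\in I. \]
Apply Lemma~\ref{lem:diff} with $u=\mu_0$ and $\sigma=4\mu$. Every section of $lP_y$ has multiplicity at least $l\mu$ at $p_i$ for $i\in I$. By the claim about the maximum in the lemma, it is therefore a section of $l(R-(\mu-\mu_0)E_I)$. In particular this divisor is big, and Lemma~\ref{lem:concave} together with \eqref{eq:volQ} gives
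\[ \frac{\mu}{2}\,|I|\,\mu_0^{m-1}\leq(\mu-\mu_0)E_I\cdot\pp{R}\leq\vol(Q_y)-\vol(P_y)\leq4m^2\delta^{-1}\mu H. \]
Since $(\epsilon/\mu_0)^{m-1}\leq(AJ)^{-1}$, we obtain
\begin{equation}\label{eq:I2}
 |I_2|\,\epsilon^{m-1}\leq\frac{16m^2}{A\delta}\,H.
\end{equation}

\subsubsection*{Large multiplicities}
Now let $R=\alpha_\gamma-(\mu_0-\epsilon)E_{I_3}$, which is nef since $\mu_0\leq(1-\gamma)s$. Every section of $lP_\gamma$ is a section of $l(R-(\sigma_*-\mu_0)E_{I_3})$. By Lemma~\ref{lem:concave}, and \eqref{eq:deriv} with $Q=\alpha$,
\[ \frac{\sigma_*}{2}\,|I_3|\,\mu_0^{m-1}\leq\vol(\alpha_\gamma)-\vol(P_\gamma)\leq\eta. \]
We have $\sigma_*^{-1}\leq w/V+24aJ/\gamma$, so
\begin{equation}\label{eq:I3}
 |I_3|\,\epsilon^{m-1}\leq\frac{2}{A}\Big(\frac{w}{V}+\frac{24a}{\gamma}\Big)\eta.
\end{equation}

The proposition follows by adding \eqref{eq:I1}, \eqref{eq:I2} and \eqref{eq:I3}, and choosing first $A$ and then $C_0$ sufficiently large. \qed

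\section{K-stability of the blowups}\label{sec:Kstab}

In this section we prove Theorem~\ref{thm:criterion}. For scalar-flat metrics the term $\kappa\,\eta(P)$ in \eqref{eq:Phi} vanishes, and we use the following isoperimetric inequality in its place.

\begin{lem}\label{lem:iso}
Every slice satisfies $H(P)\geq (mV)^{-2}\vol(P)\,\eta(P)$.
\end{lem}
\begin{proof}
Since $P$ is big, there is an effective $\mathbf{Q}$-divisor $\Delta\sim_{\mathbf{Q}}L$ on $M$ with $\ord_{F_j}(\Delta)\geq d_j$ for all $j$. As $L$ is very ample, $\Delta$ has multiplicity at most $V$ at each point. So $(M,V^{-1}\Delta)$ is log canonical (see \cite[Proposition 9.5.13]{Laz}), and $d_j\leq VA_M(F_j)$. This means $D\leq VB$, and by \eqref{eq:BH} we have $D\cdot\pp{P}\leq mVH(P)$. Now apply Lemma~\ref{lem:concave} with $Q=\alpha$ and $G=D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We assume that either $w\geq6aV$, or $M$ is Fano and $(m-1)w\geq-K_M\cdot L^{m-1}$. In both cases $w$ has a positive lower bound depending only on $(M,L)$, and
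\[ \kappa\,\alpha^m=K_M\cdot L^{m-1}+(m-1)w\geq0. \]
We take $C_0\geq2$, so that $\alpha$ is ample, $2\alpha-L$ is nef, and $\alpha^m\geq V/2$.

A non-zero holomorphic vector field on $X$ descends to a vector field on $M$ vanishing at all the $p_i$. Contracting it with a suitable section of $T^*M\otimes L^a$ shows that $aL-E$ is effective. Intersecting with $(L-C_0\epsilon E)^{m-1}$ gives $aV\geq C_0^{m-1}w$, which is false for large $C_0$. So by Theorem~\ref{thm:YTD} it remains to prove uniform K-stability. Below, the positive constants $c$, $c'$ and $C'$ depend only on $(M,L)$.

Let $P$ be a slice, and write $\Xi=\alpha^{m-1}-\pp{P}$. By (V2) this class is non-negative on nef divisors. By (V1) and homogeneity $P\cdot\pp{P}=\vol(P)$, and so $\alpha\cdot\Xi\leq\eta(P)$. Hence
\[ K_M\cdot\Xi\leq aL\cdot\Xi\leq2a\,\alpha\cdot\Xi\leq2a\,\eta(P). \]
If $w\geq6aV$, then $\kappa-2a\geq w/V-3a\geq w/(2V)$. Otherwise $M$ is Fano, so $K_M\cdot\Xi\leq0$, and we use Lemma~\ref{lem:iso} and the upper bound on $w$. In either case
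\[ \frac12H(P)+\kappa\,\eta(P)-K_M\cdot\Xi\geq2c(1+w)\vol(P)\,\eta(P). \]
Let $r\in(0,1/4)$, to be fixed shortly. Apply Proposition~\ref{prop:loss} with $\delta$ so small that
\[ \delta\leq r^m/2,\qquad (m-1)\delta\leq\min\{1/2,\ cr^mV/2\}. \]
From \eqref{eq:Phi} we find that for large $C_0$, depending on $r$,
\begin{equation}\label{eq:good}
 \Phi(P)\geq c(1+w)\vol(P)\,\eta(P),\quad\text{if }\vol(P)\geq r^m\alpha^m.
\end{equation}
For an arbitrary slice we have the crude bound
\begin{equation}\label{eq:crude}
 \Phi(P)\geq K_M\cdot\pp{P}-\kappa\,\alpha^m\geq-2aV-(m-1)w\geq-C'(1+w).
\end{equation}

Now take a test-configuration, with slices $P_t$ as in Proposition~\ref{prop:slices}. The function $v(t)=(\vol(P_t)/\alpha^m)^{1/m}$ is concave and non-increasing, with $v(0)=1$. Let $T$ be the length of the interval on which $1/4\leq v\leq1/2$, and let
\[ S=\int_{\{v\geq1/4\}}\eta(P_t)\,dt. \]
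Then $S\geq T\alpha^m/2\geq TV/4$. By concavity, for any $\rho\leq1/4$ the set $\{v<\rho\}$ has length at most $4\rho T$. Taking $\rho=1/4$ gives
\[ \int_0^\tau\eta(P_t)\,dt\leq S+T\alpha^m\leq3S. \]
Taking $\rho=r$ and using \eqref{eq:good} and \eqref{eq:crude} gives
\[ \int_0^\tau\Phi(P_t)\,dt\geq(1+w)\Big(\frac{cV}{2\cdot4^m}-\frac{16rC'}{V}\Big)S. \]
Fix $r$, depending only on $(M,L)$, so that the bracket is positive. Proposition~\ref{prop:slices} then shows that $\mathbf{M}\geq c'(1+w)\,\mathbf{J}$ for all test-configurations.
\end{proof}

\section{The topology of the moduli space}\label{sec:top}

To prove Theorem~\ref{thm:main} we need to see that the hypothesis of Theorem~\ref{thm:criterion} can only fail in high codimension.

\begin{lem}\label{lem:codim}
Let $s>0$ be rational and let $k\geq0$ be an integer, with $8sn^{1/m}<1$ and $4sk\leq1$. The configurations for which $L-sE$ is not ample form a closed algebraic subset of $\Conf_n(M)$ of codimension greater than $k$.
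\end{lem}
\begin{proof}
We can work with ordered configurations. The blowups form a smooth projective family, and ampleness is a Zariski open condition.

Let $d=\lceil n^{1/m}\rceil$, so that $4s<1/d$. The intersection of $m$ general members of $|dL|$ consists of $d^mV\geq n$ reduced points, and on their blowup $dL-E$ is base point free. Passing to subsets, we see that for each $n'\leq n$ the class $L-4sE$ is ample for a non-empty Zariski open set of $n'$-tuples.

Suppose that the non-ample locus has a component $\Sigma$ of codimension at most $k$. At the generic point of $\Sigma$, let $m_i\leq m$ be the transcendence degree of $p_i$ over $p_1,\ldots,p_{i-1}$. Then $\sum(m-m_i)\leq k$, so the set $I=\{i:m_i=m\}$ omits at most $k$ indices. The projection $\Sigma\to M^I$ is dominant, so $\Sigma$ contains a configuration for which $L-4sE_I$ is nef. Each $L-E_i$ is nef because $L$ is very ample, and since $4sk\leq1$ it follows that $L-4s\sum_{i\notin I}E_i$ is nef too. Averaging, $L-2sE$ is nef. Then $L-sE$ is ample, which is a contradiction.
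\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $w_0$ and $C_0\geq2$ from Theorem~\ref{thm:criterion}, and choose a rational $s$ between $C_0\Lambda^2\epsilon$ and $2C_0\Lambda^2\epsilon$. The quantity $\Lambda^2\epsilon n^{1/m}$ is a function of $n\epsilon^m$ which tends to zero with $n\epsilon^m$. So for large $C$ it is less than $(16C_0)^{-1}$. This gives $8sn^{1/m}<1$, and also the bound $k\geq\lfloor n^{1/m}/C\rfloor$ mentioned in the introduction. If $C\geq8C_0$, then $4sk\leq1$ as well.

Let $\mathcal{G}\subset\Conf_n(M)$ be the set where $L-sE$ is ample. By Theorem~\ref{thm:criterion} we have $\mathcal{G}\subset\U_{n,\epsilon}$, and by Lemma~\ref{lem:codim} the complement of $\mathcal{G}$ is algebraic, of real codimension at least $2k+2$. Both $\U_{n,\epsilon}$ and $\Conf_n(M)$ are manifolds. By transversality the inclusion of $\mathcal{G}$ into either of them induces isomorphisms on homotopy groups up to degree $2k$, and the result follows.
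\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
McDuff~\cite[Theorem 1.1]{McD} showed that the scanning map $\Conf_n(M)\to\Gamma_n(M)$ is an isomorphism on integral homology in any given degree once $n$ is large. Church~\cite{Chu} showed that each rational Betti number of $\Conf_n(M)$ is eventually constant. Since $k\to\infty$ as $n\to\infty$, uniformly in $\epsilon$, part (1) follows from Theorem~\ref{thm:main}.

Now let $M=\mathbf{P}^m$. The class $(m-1)\alpha+\epsilon K_X$ is a non-zero multiple of $L$, so isomorphisms of polarized blowups descend to $\mathbf{P}^m$. This justifies calling $\mathcal{M}_{n,\epsilon}$ the moduli stack. Its rational cohomology is the $G$-equivariant cohomology of $\U_{n,\epsilon}$, for $G=SU(m+1)$. The scanning map defined by the Fubini-Study metric is $G$-equivariant, so it is enough to compute $H^*_G(\Gamma_n(M);\mathbf{Q})$.

The homotopy quotient of $\mathbf{P}^m$ is a projective bundle $W\to BG$ with
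\[ H^*(W;\mathbf{Q})=\mathbf{Q}[c_2,\ldots,c_{m+1}][h]/(\chi), \]
and its vertical tangent bundle has Euler class $\chi'(h)$. The cohomology of the fiberwise compactification of this bundle is generated over $H^*(W;\mathbf{Q})$ by the Thom class $u$, with the single relation $u(u-\chi')=0$. Rationally this sphere bundle is therefore the homotopy fiber of the map $W\times K(\mathbf{Q},2m)\to K(\mathbf{Q},4m)$ given by $u(u-\chi')$. We take sections along the fibers of $W\to BG$, as in Haefliger~\cite{Hae}. The class $u$ pulls back to the universal class $x(h)$, whose leading coefficient is the intersection number $n$. So the homotopy quotient of $\Gamma_n(M)$ is rationally a principal fibration with base and fiber
\[ BG\times\prod_{i=1}^mK(\mathbf{Q},2i)\qquad\text{and}\qquad\prod_{i=m}^{2m}K(\mathbf{Q},2i-1), \]
classified by $r_m,\ldots,r_{2m}$. Its cohomology is that of the Koszul complex of these elements.

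It remains to check that the $r_i$ form a regular sequence when $n>m+1$. They are $m+1$ weighted homogeneous polynomials in $2m$ variables, so we need their zero set in $\mathbf{C}^{2m}$ to have dimension at most $m-1$. On this set $x(\lambda)\in\{0,\chi'(\lambda)\}$ for each root $\lambda$ of $\chi$. If $\chi$ had $m+1$ distinct roots, then Lagrange interpolation would give
\[ n=\sum_\lambda\frac{x(\lambda)}{\chi'(\lambda)}\leq m+1. \]
So $\chi$ has $j\leq m$ distinct roots. Such polynomials depend on $j-1$ parameters, since the coefficient of $h^m$ vanishes. For each of them, prescribing the values $x(\lambda)$ imposes $j$ independent conditions on $x_1,\ldots,x_m$. The dimension is thus at most $(j-1)+(m-j)=m-1$, as required. For $m=2$ the Poincar\'e series is
\[ \frac{(1-t^4)(1-t^6)(1-t^8)}{(1-t^2)(1-t^4)^2(1-t^6)}=\frac{1+t^4}{1-t^2}. \qedhere \]
\end{proof}

\end{document}
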